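# Graph Connectivity Has Randomized and Nondeterministic Communication Complexity $(\tfrac12+o(1))N\log N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties who split the edges of an $N$-vertex graph can decide whether it is connected with $(1+o(1))N\log N$ bits, and no deterministic protocol does better. Zhang recently proved a nondeterministic lower bound of $(\frac15-o(1))N\log N$. For randomized protocols with constant error and unrestricted rounds, the best published lower bound is $\Omega(N)$.

We determine these complexities, including the leading constant. The nondeterministic complexity, the zero-error complexity, and the randomized complexity for every fixed error in $(0,\frac12)$ all equal $(\frac12+o(1))N\log N$.

The lower bound holds when each party has a perfect matching. There it extends to every advantage $\omega(1/\log N)$ over random guessing, and this range is best possible. The upper bound comes from a new protocol for arbitrary graphs that costs half as much as sending a spanning forest.

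## 1 Introduction

In the problem $\mathsf{Conn}_N$, Alice and Bob hold disjoint sets of edges on the same $N$ vertices and must decide whether the union is connected. In $\mathsf{bConn}_N$, each holds a perfect matching between two fixed sets of $N/2$ vertices, so the question is whether the union is a Hamiltonian cycle.

Alice can describe her components with $(1+o(1))N\log N$ bits. Hajnal, Maass, and Turán [HMT88] gave the matching deterministic lower bound, using the fact that the matrix recording whether two set partitions join to a single block has full rank.¹ Babai, Frankl, and Simon [BFS86] reduced set disjointness to connectivity, which by [KS92, Raz92] gives a randomized lower bound of $\Omega(N)$. Raz and Spieker [RS95] proved a nondeterministic lower bound of $\Omega(N\log\log N)$. Randomized $\Omega(N\log N)$ bounds were later shown for one round [SW15] and two rounds [RRV26].

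The closest work to ours is by Zhang [Zha26], whose main theorem is that the nondeterministic complexity is $\Theta(N\log N)$. His proof gives the constant $\frac15$. He also proves randomized lower bounds of $\Omega(N\log\min(1/\varepsilon,N))$ for error $\varepsilon$, and $\Omega((N/r)\log N)$ for $r$ rounds. Neither is superlinear for constant error and unrestricted rounds.

¹ The constant $1$ survives the requirement that the edge sets be disjoint. Almost all partitions of $M$ points have at most $M/\sqrt{\log M}$ blocks. Restrict to these, realize each block as a star whose center is private to its owner, and attach unused centers to a fixed point.

### 1.1 Our Results

**Theorem 1.1** (Informal version of Theorems 4.1 and 5.1). *Fix $\varepsilon\in(0,\frac12)$. The nondeterministic, zero-error, and $\varepsilon$-error randomized communication complexities of $\mathsf{Conn}_N$ are all $(\frac12+o(1))N\log N$.*

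Thus randomness saves exactly a factor of two over deterministic protocols, and nondeterminism saves no more.

For two matchings, the bound is attained when Alice sends her whole input. We determine how much error must be allowed before this protocol can be beaten by a constant factor.

**Theorem 1.2** (Informal version of Theorem 4.1 and Remark 4.3). *A protocol for $\mathsf{bConn}_N$ that is correct with probability $\frac12+\omega(1/\log N)$ needs $(\frac12-o(1))N\log N$ bits. Success probability $\frac12+\Omega(1/\log N)$ is achievable with $(\frac13+o(1))N\log N$ bits.*

In particular, the randomized $\Omega(N\log N)$ bound conjectured in [AEGLMN22] holds. Corollary 4.2 gives the consequences for cut queries and streaming.

### 1.2 Related Work

**Lower bound techniques.** We use the corruption method [BFS86, Raz92] on layered instances like those in [AN21, RRV26, Zha26]. From [Zha26] we take the observation that two matchings with the same shortcut differ by a 3-cycle, whose orientation decides whether Hamiltonicity survives. Conditioning on a prefix of one input and a suffix of the other is the direct sum device of [BBCR10]. Extracting 3-cycles from two families of changes that overlap in one point recalls Bochert's argument for permutation groups [Boc89].

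**Protocols.** Our protocol combines edge sampling in the spirit of Karger, Klein, and Tarjan [KKT95] with hashing in the spirit of Slepian and Wolf [SW73].

**What remains open.** We do not determine the second-order term. We also do not improve the quantum lower bound $\Omega(N)$ of [IKLSW12].

## 2 Technical Overview

### 2.1 Lower Bound

Our inputs consist of $k=N^{1-o(1)}$ disjoint paths through $K$ layers. The paths define a permutation $\pi$ of $[k]$, and the graph is connected exactly when $\pi$ is a $k$-cycle. Each of $n=kK\approx N/2$ middle vertices $v$ has an incoming edge from Alice and an outgoing edge from Bob.

Suppose a protocol uses noticeably fewer than $n\log k$ bits. In a typical rectangle, the two edges at $v$ then retain noticeably more than $\log k$ bits of entropy in total. Neither edge alone can carry more than $\log k$ bits, so for many $v$ both are uncertain. This threshold is the source of the constant $\frac12$.

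The permutation $\pi$ has only $k\log k$ bits of entropy, so at most vertices it says almost nothing about either edge. From this we deduce an approximate symmetry of the rectangle. Draw three independent candidates for Bob's edge at $v$, and rotate the continuations of the three paths through them. Alice's side of the rectangle contains about as many inputs with the rotated behavior as with the original one. One orientation of the rotation splits $\pi$ into three cycles.

To handle error close to $\frac12$, we must lose almost no mass in passing from connected to disconnected inputs. We therefore weight the rotations so that the two shorter cycles range over many scales.

### 2.2 Upper Bound

Alice spends $\log N$ bits on an edge only when it is likely to merge two of Bob's current components. Almost every other edge lies inside one component. If that component has at most $\sqrt N$ vertices, one endpoint leaves only $\sqrt N$ possibilities for the other. Otherwise it is one of at most $\sqrt N$ large components, and Bob can name it. Either way the edge costs $\frac12\log N$ bits. Letting the party with fewer components play Bob makes the total $\frac12N\log N$.

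## 3 Preliminaries

**Notation.** We write $\log$ for the binary logarithm and $[k]=\{1,\dots,k\}$. Prefixes and suffixes of tuples are written $a_{<v}$ and $b_{>v}$. Indices of triples are taken modulo 3. Constants in $O_\delta(\cdot)$ depend only on $\delta$.

For $x,y\ge0$, let $\Delta(x,y)=\max(0,1-y/x)$ if $x>0$, and let $\Delta(0,y)=0$. Then
$$\Delta(x,z)\le\Delta(x,y)+\Delta(y,z).\tag{1}$$
This is trivial if $x=0$ or $y=0$. Otherwise it follows from $\min(1,z/x)\ge\min(1,y/x)\min(1,z/y)$.

**Information theory.** Entropy, mutual information, and total variation distance are denoted $\mathbb H$, $\mathbb I$, and $\|\cdot\|$. We use the chain rule and Pinsker's inequality $\|p-q\|\le\sqrt{\mathbb D_{\mathsf{KL}}(p\Vert q)/2}$.

**Communication complexity.** Protocols may use public coins and any number of rounds. The transcript determines the output, which costs at most one extra bit. We write $\mathbf R_\varepsilon$ for worst-case communication with error at most $\varepsilon$ on every input. We write $\mathbf Z$ for the expected communication, on the worst input, of protocols that never err. Finally, $\mathbf N$ is the logarithm of the least number of 1-monochromatic rectangles covering the 1-inputs.

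## 4 Lower Bound for Connectivity

**Theorem 4.1.** *Let $\varepsilon=\varepsilon(N)\ge0$ satisfy $(\frac12-\varepsilon)\log N\to\infty$. For even $N$, each of $\mathbf R_\varepsilon(\mathsf{bConn}_N)$, $\mathbf Z(\mathsf{bConn}_N)$, and $\mathbf N(\mathsf{bConn}_N)$ is at least $(\frac12-o(1))N\log N$. The same holds for $\mathsf{Conn}_N$, for all $N$.*

**Corollary 4.2.** *With any fixed error below $\frac12$, deciding connectivity requires $(\frac14-o(1))N$ cut queries. A $p$-pass streaming algorithm requires $(\frac12-o(1))N\log N/(2p-1)$ bits of space, for every $p$.*

*Proof.* On an instance of $\mathsf{bConn}_N$, the parties answer a cut query by exchanging their counts, using $2\log N+O(1)$ bits. They simulate $p$ passes by sending the memory state $2p-1$ times. ∎

**Remark 4.3.** The range of $\varepsilon$ is optimal for $\mathsf{bConn}_N$. The signs of the two matchings determine the parity of the number of cycles. After exchanging signs, the parties only need to detect inputs with at least three cycles, the shortest of which has length $\ell\le N/3$.

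They choose $j\in\{0,\dots,\lfloor\log N\rfloor\}$ uniformly and walk $\lfloor N/(3\cdot2^j)\rfloor$ steps from each of $2^j$ public random vertices. This costs $\frac13N\log N+O(N)$ bits. For the $j$ with $N/6<2^j\ell\le N/3$, some walk closes a shortest cycle with probability at least $1-e^{-1/6}$. So disconnectedness is detected with probability at least some $\rho=\Omega(1/\log N)$. When nothing is detected, the parties accept with probability $\frac12+\frac\rho4$. The advantage is at least $\rho/4$.

**Layered inputs.** Let $k\ge3$, $K\ge2$, and $n=kK$. Take disjoint sets $U_1,V_1,\dots,U_K,V_K,U_{K+1}$ of size $k$. Number the vertices of $V_1,\dots,V_K$ by $1,\dots,n$, layer by layer. Alice's input $a=(a_v)_{v\in[n]}$ restricts to a bijection $V_t\to U_t$ for each $t$. Bob's input $b$ restricts to a bijection $V_t\to U_{t+1}$ for each $t$.

The edges $a_v\to v\to b_v$ form $k$ disjoint paths, called *strands*, from the *sources* $U_1$ to the *sinks* $U_{K+1}$. Label both of these sets by $[k]$, and let $\pi(a,b)$ map each source to the sink of its strand. Gluing each sink to the source with the same label gives a simple graph. It is an instance of $\mathsf{bConn}_{2n}$ whose components correspond to the cycles of $\pi(a,b)$.

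Every permutation arises from equally many inputs. Hence the set $Y$ of connected inputs has size
$$|Y|=(k!)^{2K}/k\ge(k/e)^{2n}/k.$$
Let $\mu$ be the uniform distribution on $Y$. The following lemma is the main step.

**Lemma 4.4.** *Fix $\delta\in(0,\frac14)$ and let $k$ be sufficiently large. Suppose $3\le J\le k^{\delta/10}$ and $K\ge J^6\log k$. There is a distribution $\nu$ on disconnected layered inputs such that every rectangle $\mathcal R$ with*
$$|\mathcal R\cap Y|\ge k^{(1+3\delta)n}\qquad\text{and}\qquad|\mathcal R\cap Y|\ge|\mathcal R|/k!\tag{2}$$
*satisfies $\nu(\mathcal R)\ge\bigl(1-O_\delta(1/\ln J)\bigr)\,\mu(\mathcal R)$.*

We derive the theorem from the lemma here and prove the lemma in Section 4.1.

*Proof of Theorem 4.1.* Put $\gamma=\frac12-\varepsilon$ and choose
$$J=2^{\sqrt{(\log N)/\gamma}},\qquad K=\lceil J^6\log N\rceil,\qquad k=\lfloor N/(2K)\rfloor.$$
Then $\gamma\log J\to\infty$ and $\log J=o(\log N)$. In particular $n\log k=(\frac12-o(1))N\log N$, and Lemma 4.4 applies for every fixed $\delta$ once $N$ is large.

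To reach exactly $N$ vertices, replace one vertex by a fixed path whose edges have alternating owners, with the two original edges attached at its ends. This preserves connectivity, and for even $N$ it gives an instance of $\mathsf{bConn}_N$.

Suppose a protocol has error $\varepsilon$ and cost at most $(1-4\delta)n\log k$. For each fixing of the coins, the accepted layered inputs split into at most $k^{(1-4\delta)n}$ disjoint rectangles. Those violating the first condition of (2) have total $\mu$-measure at most $k(e^2k^{-\delta})^n$. Those violating the second have total $\mu$-measure at most $k/k!$, since they are disjoint. Both quantities are $o(\gamma)$.

Apply Lemma 4.4 to the remaining rectangles and average over the coins. This gives
$$\varepsilon\ge(1-o(\gamma))\,(1-\varepsilon-o(\gamma)),$$
which contradicts $1-2\varepsilon=2\gamma$. Since $\delta$ is arbitrary, the bound on $\mathbf R_\varepsilon$ follows.

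For $\mathbf N$, use the parameters for $\varepsilon=\frac13$. A 1-monochromatic rectangle satisfies the second condition of (2) and has $\nu$-measure zero. It therefore has fewer than $k^{(1+3\delta)n}$ elements, and covering $Y$ takes at least $k^{(1-3\delta-o(1))n}$ such rectangles.

For $\mathbf Z$, stop a zero-error protocol once it would exceed $(1+\delta)\mathbf Z$ bits, and output a random bit in that case. By Markov's inequality, the error is a constant below $\frac12$. Apply the randomized bound and let $\delta\to0$. ∎

### 4.1 Proof of Lemma 4.4

Fix $\mathcal R=\mathcal A\times\mathcal B$ satisfying (2), and put $Y_{\mathcal R}=\mathcal R\cap Y$. Let $(A,B)$ be uniform on $Y_{\mathcal R}$ and let $P=\pi(A,B)$. In expectations, $v$ is uniform on $[n]$ and independent of $(A,B)$, unless it is summed over. We use four conditional distributions:

- $p_v$ is the law of $A_v$ given $A_{<v}$, and $r_v$ is its law given $(A_{<v},B,P)$.
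- $q_v$ is the law of $B_v$ given $B_{>v}$, and $r'_v$ is its law given $(B_{>v},A,P)$.

Put $\eta=J^{-3}$. We first show that the extra conditioning has little effect.

**Lemma 4.5.** *We have $\mathbb E\|r_v-p_v\|\le\eta$ and $\mathbb E\|r'_v-q_v\|\le\eta$.*

*Proof.* By (2), $\mathbb I(A;B)\le\log(|\mathcal R|/|Y_{\mathcal R}|)\le\log k!$. Hence
$$\sum_v\mathbb I(A_v;B,P\mid A_{<v})=\mathbb I(A;B,P)\le\mathbb I(A;B)+\mathbb H(P)\le2k\log k.$$
Pinsker's and Jensen's inequalities give $\mathbb E\|r_v-p_v\|\le\sqrt{(\log k)/K}\le\eta$. For Bob, apply the chain rule in the reverse order. ∎

Call a vertex $z$ *light* for $q_v$ if $0<q_v(z)\le J^{-4}$. Call $v$ *free* for an input $(a,b)$ if all of the following hold:

1. The prefix $a_{<v}$ and the suffix $b_{>v}$ each have positive probability.
2. Every value of $p_v$ is at most $1-\delta$.
3. The light vertices have total $q_v$-mass at least $\delta$.

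This depends only on $(a_{<v},b_{>v})$. For free $v$, let $\tilde q_v$ be $q_v$ conditioned on the light vertices. Then $\tilde q_v\le q_v/\delta$, and every value of $\tilde q_v$ is at most $1/(\delta J^4)$.

**Lemma 4.6.** *With probability $1-O((\log k)^2/n)$, at least $\delta n$ indices are free for $(A,B)$.*

*Proof.* Let $\Pr_A$ and $\Pr_B$ be the marginal laws of $A$ and $B$. The expectation of $|Y_{\mathcal R}|\Pr_A(A)\Pr_B(B)$ is at most 1. So with probability at least $1-2^{-n}$,
$$\sum_v\Bigl(\log\frac1{p_v(A_v)}+\log\frac1{q_v(B_v)}\Bigr)=\log\frac1{\Pr_A(A)\Pr_B(B)}\ge\log|Y_{\mathcal R}|-n.$$

The variables $\log(1/p_v(A_v))-\mathbb H(p_v)$ are martingale differences. Each has variance $O((\log k)^2)$, because $\log(1/p_v(A_v))$ exceeds $\log k+s$ with probability at most $2^{-s}$. The same holds for Bob in the reverse order. By Chebyshev's inequality and (2), with the probability claimed in the lemma,
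$$\frac1n\sum_v\bigl(\mathbb H(p_v)+\mathbb H(q_v)\bigr)\ge(1+3\delta)\log k-3.\tag{3}$$

Both entropies are always at most $\log k$. If $v$ is not free, then either $\mathbb H(p_v)\le1+\delta\log k$ or $\mathbb H(q_v)\le1+\delta\log k+4\log J$. In either case their sum is at most $(1+1.4\delta)\log k+1$. With fewer than $\delta n$ free indices, the left side of (3) would be at most $(1+2.4\delta)\log k+1$. This is impossible for large $k$. ∎

**Patterns.** A *context* is a triple $\omega=(v,a_{<v},b_{>v})$. If $v\in V_t$, define
$$F^-=U_t\setminus\{a_j:j<v\},\qquad F^+=U_{t+1}\setminus\{b_j:j>v\},\qquad F=F^-\cup F^+.$$
Then $|F|=k+1$. The distributions $p_v$ and $q_v$ are supported on $F^-$ and $F^+$, respectively. A *pattern* is a bijection $\alpha:F\to U_{K+1}\cup\{*\}$ with $\alpha^{-1}(*)\in F^-$.

Every input $a$ with prefix $a_{<v}$ has a pattern. Walk forward from $x\in F$. Put $\alpha(x)=*$ if the walk meets $v$, and otherwise let $\alpha(x)$ be the sink it reaches. These walks use only $a$ and $b_{>v}$, and $\alpha^{-1}(*)=a_v$. Let
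$$w(\alpha)=\#\{a\in\mathcal A:\ a\text{ has prefix }a_{<v}\text{ and pattern }\alpha\}.$$
The function $w$ depends only on the context.

For $z\in F^+$, the *shortcut* $\alpha/z:F\setminus\{z\}\to U_{K+1}$ agrees with $\alpha$, except that it sends $\alpha^{-1}(*)$ to $\alpha(z)$. Following each strand to its first vertex in $F$ gives a bijection $\beta:U_1\to F\setminus\{b_v\}$, which depends only on $(a_{<v},b)$. We have
$$\pi(a,b)=(\alpha/b_v)\circ\beta.\tag{4}$$

For a triple $\mathbf z=(z_1,z_2,z_3)$ of distinct vertices of $F^+$, define the *rotation* $\alpha^{\mathbf z}$ by $\alpha^{\mathbf z}(z_{i+1})=\alpha(z_i)$, with all other values unchanged. Put
$$\mathrm{loss}(\mathbf z)=\Delta\bigl(w(\alpha),w(\alpha^{\mathbf z})\bigr),$$
and put $\mathrm{loss}(\mathbf z)=0$ if the entries are not distinct. In expectations, $\omega$ and $\alpha$ are the context and pattern of $(A,B)$ at $v$.

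The next lemma is the approximate symmetry described in Section 2.1.

**Lemma 4.7.** *We have $\mathbb E\bigl[\mathbf 1(v\text{ free})\cdot\mathbb E_{\mathbf z\sim\tilde q_v^{\otimes3}}\,\mathrm{loss}(\mathbf z)\bigr]\le36\eta/\delta^4$.*

*Proof.* A *state* is a pair $\xi=(\alpha,u')$ consisting of a pattern and a vertex $u'\in F^-$. Write $u=\alpha^{-1}(*)$. For $z\in F^+$, let $T_z\xi=(\alpha',u)$, where $\alpha'$ is the unique pattern with $\alpha'(u')=*$ and $\alpha'/z=\alpha/z$. Thus $T_z$ is an involution, and it fixes $\xi$ when $u'=u$. When $u'\ne u$, the only changed values are
$$\alpha'(u')=*,\qquad\alpha'(u)=\alpha(z),\qquad\alpha'(z)=\alpha(u').\tag{5}$$

Given $\omega$, let $\lambda_\omega$ be the law of the state formed by the pattern of $A$ and an independent $u'\sim p_v$. Put $W(\alpha,u')=w(\alpha)p_v(u')$. We claim that, for $z\sim q_v$ and $\xi\sim\lambda_\omega$ independent given $\omega$,
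$$\mathbb E\,\|T_z\lambda_\omega-\lambda_\omega\|\le4\eta,\qquad\mathbb E\,\Delta\bigl(W(\xi),W(T_z\xi)\bigr)\le3\eta.\tag{6}$$

To prove this, compare three ways of generating $(\omega,z,\alpha,u')$ from $(v,A,B)$:

- (E0) Take $z=B_v$ and a fresh sample $u'\sim r_v$.
- (E1) Take $z=B_v$ and a fresh sample $u'\sim p_v$.
- (E2) Take fresh independent samples $z\sim q_v$ and $u'\sim p_v$.

By Lemma 4.5, consecutive laws are within distance $\eta$. For (E1) and (E2), this uses that $(\omega,\alpha)$ is a function of $(v,A,B_{>v})$. The claim (6) concerns (E2).

Condition on $(v,A_{<v},B,P)$. By (4), $A$ is then uniform among the inputs in $\mathcal A$ with the given prefix and one prescribed shortcut at $B_v$. For each $u\in F^-$, exactly one pattern $\alpha_u$ has this shortcut and satisfies $\alpha_u(u)=*$. Hence $r_v(u)$ is proportional to $w(\alpha_u)$. Also, $T_{B_v}(\alpha_u,u')=(\alpha_{u'},u)$.

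In (E0), $u$ and $u'$ are conditionally independent with the same law. So (E0) is invariant under applying $T_z$ to the state. As (E2) is within $2\eta$ of (E0), the first bound in (6) follows.

In (E1), the conditional expectation of $\Delta(W(\xi),W(T_z\xi))$ equals
$$\sum_{u,u'}\max\bigl(0,\ r_v(u)p_v(u')-r_v(u')p_v(u)\bigr)=\|r_v\otimes p_v-p_v\otimes r_v\|\le2\|r_v-p_v\|.$$
Its average is at most $2\eta$, and passing to (E2) adds at most $\eta$. This proves (6).

Now, given $\omega$, draw $z_1,z_2,z_3\sim q_v$ and $\xi_0=(\alpha,u')\sim\lambda_\omega$ independently. Apply $T_{z_1},T_{z_2},T_{z_3},T_{z_1}$ in this order, obtaining $\xi_1,\dots,\xi_4$.

Conditioned on $(\omega,\mathbf z)$, the distance between the law of $\xi_j$ and $\lambda_\omega$ is at most the sum of $\|T_z\lambda_\omega-\lambda_\omega\|$ over the first $j$ maps. This is the triangle inequality, so the repetition of $z_1$ causes no difficulty. By (1) and (6),
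$$\mathbb E\,\Delta\bigl(W(\xi_0),W(\xi_4)\bigr)\le\sum_{j=0}^3(3\eta+4j\eta)=36\eta.$$

Suppose $u'\ne u$ and the $z_i$ are distinct. Call the value of the pattern at the second coordinate of the state the *buffer*. By (5), $T_z$ exchanges the roles of $u$ and $u'$, and swaps the buffer with the value at $z$. The buffer and the values at $z_1,z_2,z_3$ therefore evolve as
$$(y_0;y_1,y_2,y_3)\to(y_1;y_0,y_2,y_3)\to(y_2;y_0,y_1,y_3)\to(y_3;y_0,y_1,y_2)\to(y_0;y_3,y_1,y_2).$$
Hence $\xi_4=(\alpha^{\mathbf z},u')$, and $\Delta(W(\xi_0),W(\xi_4))=\mathrm{loss}(\mathbf z)$.

If $v$ is free, then $u'\ne u$ has probability at least $\delta$ given $(\omega,\alpha,\mathbf z)$. Also $\tilde q_v^{\otimes3}\le\delta^{-3}q_v^{\otimes3}$. The lemma follows. ∎

It remains to count the disconnected inputs that rotations produce.

*Proof of Lemma 4.4.*

**The distribution $\nu$.** For a permutation with exactly three cycles, let $\ell$ be the length of a shortest cycle. Call the permutation *long* if $\ell\ge k/J$ and *short* otherwise. Give it weight
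$$\psi=\begin{cases}1&\text{if it is long},\\ 3J\ell/(\delta^2k)&\text{if it is short}.\end{cases}$$
All other permutations have weight zero. We apply the same terms to an input through $\pi(a,b)$, and let $\nu$ be proportional to $\psi$.

There are $k!/(\ell_1\ell_2\ell_3)$ ordered lists of three disjoint cycles covering $[k]$ with lengths $\ell_1,\ell_2,\ell_3$. Since $k=\ell_1+\ell_2+\ell_3$, the total weight of long permutations, divided by $(k-1)!$, is
$$\frac16\sum\frac{k}{\ell_1\ell_2\ell_3}=\frac12\sum\frac1{\ell_1\ell_2}\le\frac12(1+\ln J)^2.$$
Here both sums are over triples with sum $k$ and entries at least $k/J$.

For short permutations, order the lengths increasingly, so that $\ell_3\ge k/3$. Their total weight, divided by $(k-1)!$, is at most
$$\frac{9J}{\delta^2k}\sum_{\ell_1<k/J}\ \sum_{\ell_2=\ell_1}^k\frac1{\ell_2}\le\frac{9J}{\delta^2k}\int_0^{k/J}\Bigl(1+\ln\frac kx\Bigr)dx=\frac{9(2+\ln J)}{\delta^2}.$$
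Therefore
$$\frac1{|Y|}\sum_{(a,b)}\psi(a,b)\le\frac12\ln^2J+O_\delta(\ln J).\tag{7}$$
It now suffices to prove
$$\frac1{|Y_{\mathcal R}|}\sum_{(a,b)\in\mathcal R}\psi(a,b)\ge\frac12\ln^2(J/3)-O_\delta(1).\tag{8}$$

**Moves.** Let $(a,b)\in Y_{\mathcal R}$, let $v$ be free, and write $\pi=\pi(a,b)$. For $z\in F^+$, let $\sigma(z)=\pi^{-1}(\alpha(z))$ be the source of the strand through $z$. The injection $\sigma$ is also determined by $(a_{\le v},b)$, since $\sigma(z)=\beta^{-1}(z)$ for $z\ne b_v$ and $\sigma(b_v)=\beta^{-1}(a_v)$.

Call $\mathbf z$ *oriented* if its entries are distinct and light, and $\sigma(z_1),\sigma(z_2),\sigma(z_3)$ occur in this cyclic order along $\pi$. For such a triple, let $I_i$ be the arc of $\pi$ that starts just after $\sigma(z_{i-1})$ and ends at $\sigma(z_i)$. Define
$$\ell_i=|I_i|,\qquad x_i=\tilde q_v\bigl(\sigma^{-1}(I_i)\bigr),\qquad h(\mathbf z)=\frac16\prod_{i=1}^3\min\Bigl(J,\frac1{x_i}\Bigr).$$
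Put $h(\mathbf z)=0$ for all other triples. Note that $h\le J^3=1/\eta$.

A *move* is a tuple $(a,b,v,\mathbf z,a')$ with $a,b,v$ as above, $\mathbf z$ oriented, and $a'\in\mathcal A$ having prefix $a_{<v}$ and pattern $\alpha^{\mathbf z}$. Its *target* is $(a',b)\in\mathcal R$.

We have $a'_v=a_v$, so the target has the same map $\sigma$. The permutation $\pi(a',b)$ sends $\sigma(z_{i+1})$ to $\pi(\sigma(z_i))$ and otherwise agrees with $\pi$. Its cycles are therefore exactly $I_1,I_2,I_3$.

Give the move the weight $h(\mathbf z)/\max(w(\alpha),w(\alpha^{\mathbf z}))$. We use two properties of these weights.

- (M1) For fixed $(a,b,v,\mathbf z)$, the weights sum to $h(\mathbf z)(1-\mathrm{loss}(\mathbf z))$.
- (M2) The data $(a',b,v,\mathbf z)$ determine $\alpha$, the $x_i$, and $h(\mathbf z)$. At most $w(\alpha)$ moves share these data, so their weights sum to at most $h(\mathbf z)$.

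Let $s_v(a,b)=1/\lceil\delta n\rceil$ if $v$ is among the first $\lceil\delta n\rceil$ free indices for $(a,b)$, and let $s_v(a,b)=0$ otherwise. For every input, $\sum_vs_v\le1$. Since $s_v$ depends only on $(a_{<v},b)$, a move at $v$ does not change $s_v$.

We prove (8) by bounding
$$\Phi=\mathbb E\sum_vs_v(A,B)\ \mathbb E_{\mathbf z\sim\tilde q_v^{\otimes3}}\,h(\mathbf z)$$
from both sides. Write $\Phi=\Phi_{\rm long}+\Phi_{\rm short}$, according to whether $\min_i\ell_i\ge k/J$.

**Lower bound on $\Phi$.** Fix $(a,b)\in Y_{\mathcal R}$ and a free $v$. Arrange intervals of lengths $\tilde q_v(z)$ around a circle of circumference 1, in the order of the $\sigma(z)$ along $\pi$. Three independent uniform points on the circle select $\mathbf z\sim\tilde q_v^{\otimes3}$.

With probability $\frac12$ the points are in positive cyclic order. Conditioned on this, their gaps $(g_1,g_2,g_3)$ are uniform on the simplex, with density 2 in $(g_1,g_2)$. Two points share an interval with probability at most $3/(\delta J^4)$. If they are in positive order and in distinct intervals, then $\mathbf z$ is oriented and $|x_i-g_i|\le1/(\delta J^4)$.

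The formula for $h$ is $J^4$-Lipschitz in $(x_1,x_2,x_3)$ in the maximum norm. Using $g_1+g_2+g_3=1$ and symmetry, we get
$$\mathbb E_{\mathbf z}h(\mathbf z)+O_\delta(1)\ge\iint_{\min g_i\ge1/J}\frac{dg_1\,dg_2}{6g_1g_2g_3}=\iint_{\min g_i\ge1/J}\frac{dg_1\,dg_2}{2g_1g_2}\ge\frac12\ln^2(J/3).$$
The last step restricts the integral to $g_1,g_2\in[1/J,1/3]$. By Lemma 4.6, $\sum_vs_v=1$ except with probability $O((\log k)^2/n)$. Since $J\le k\le n$, it follows that
$$\Phi\ge\frac12\ln^2(J/3)-O_\delta(1).\tag{9}$$

**Long targets.** We have $s_v\le1/(\delta n)$ and $h\le1/\eta$. By Lemma 4.7, inserting the factor $1-\mathrm{loss}(\mathbf z)$ changes each of $\Phi_{\rm long}$ and $\Phi_{\rm short}$ by $O_\delta(1)$.

After this insertion, (M1) expresses $|Y_{\mathcal R}|\Phi_{\rm long}$ as a sum over moves with long targets. Each move contributes its weight times $s_v\prod_i\tilde q_v(z_i)$.

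Fix a target and an index $v$. There are six ways to assign $z_1,z_2,z_3$ to its three cycles. By (M2), each assignment contributes at most $s_v\cdot x_1x_2x_3/(6x_1x_2x_3)=s_v/6$. So each target receives at most $\sum_vs_v\le1$, and
$$\Phi_{\rm long}\le\frac1{|Y_{\mathcal R}|}\sum_{\text{long }(a',b)\in\mathcal R}\psi(a',b)+O_\delta(1).\tag{10}$$

**Short targets.** Here we gain a factor by forcing $v$ itself to lie on a shortest cycle. Let $\mathcal E$ be the event that $\mathbf z$ is oriented and $\ell_1=\min_i\ell_i<k/J$. For free $v$ and $z_1\in F^+$, define
$$\varphi(z_1)=\mathbb E_{z_2,z_3\sim\tilde q_v}\bigl[h(\mathbf z)(1-\mathrm{loss}(\mathbf z))\mathbf 1(\mathcal E)\bigr].$$
Put $\varphi=0$ if $v$ is not free.

A cyclic shift of $\mathbf z$ preserves $h$ and $\mathrm{loss}$, and shifts the $\ell_i$. Together with $s_v\le1/(\delta n)$ and $\tilde q_v\le q_v/\delta$, this gives
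$$\Phi_{\rm short}\le\frac3{\delta^2}\,\mathbb E\,\mathbb E_{z_1\sim q_v}\varphi(z_1)+O_\delta(1).$$
The function $\varphi$ is determined by $(v,A,P,B_{>v})$, because $\sigma(z)=P^{-1}(\alpha(z))$. Its values lie in $[0,1/\eta]$. The second bound of Lemma 4.5 therefore yields
$$\Phi_{\rm short}\le\frac3{\delta^2}\,\mathbb E\,\varphi(B_v)+O_\delta(1).$$

By (M1), $|Y_{\mathcal R}|\,\mathbb E\varphi(B_v)$ is a sum over the moves that satisfy $z_1=b_v$ and $\mathcal E$. Each move contributes its weight times $\tilde q_v(z_2)\tilde q_v(z_3)/n$.

Fix a short target, with shortest cycle length $\ell$. For each $v$, there are two ways to assign $z_2,z_3$ to the other two cycles. By (M2), this $v$ contributes at most $2J/(6n)$. Moreover, the strand through $v$ has source $\sigma(b_v)$, which must lie on a shortest cycle. At most $3\ell K$ indices $v$ have this property. So the target receives at most $J\ell/k$, and
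$$\Phi_{\rm short}\le\frac1{|Y_{\mathcal R}|}\sum_{\text{short }(a',b)\in\mathcal R}\psi(a',b)+O_\delta(1).\tag{11}$$

Inequalities (9), (10), and (11) give (8). Together with (7), this proves the lemma. ∎

## 5 Upper Bound for Connectivity

**Theorem 5.1.** *We have $\mathbf N(\mathsf{Conn}_N)\le\frac12N\log N+O(N)$. For $\varepsilon\ge1/\log N$, both $\mathbf R_\varepsilon(\mathsf{Conn}_N)$ and $\mathbf Z(\mathsf{Conn}_N)$ are at most $\frac12N\log N+O(N\log\log N)$.*

Together with Theorem 4.1, this gives Theorem 1.1. The randomized bounds come from the following protocol.

**Lemma 5.2.** *For large $N$, there is a protocol for $\mathsf{Conn}_N$ that always sends at most $\frac12N\log N+O(N\log\log N)$ bits, never outputs a wrong answer, and aborts with probability at most $1/\log N$.*

*Proof of Theorem 5.1.* For $\mathbf R_\varepsilon$, answer arbitrarily after an abort. For $\mathbf Z$, send a spanning forest after an abort, which adds $O(N)$ bits in expectation.

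For $\mathbf N$, one party owns at most $N/2$ edges of any given spanning tree. These edges form the certificate. Their owner checks that it holds them, and the other party checks that they make its own graph connected. To encode the edges, root the forest they form, mark the non-roots with $N$ bits, and list their parents. ∎

### 5.1 Proof of Lemma 5.2

The parties exchange the numbers $c_{\mathsf A},c_{\mathsf B}$ of components of their own graphs. After swapping roles if necessary, $c_{\mathsf B}\le c_{\mathsf A}$. Alice replaces each of her components by a directed path on the same vertices, which does not change the components of the union. She now has $m=N-c_{\mathsf A}$ edges, with distinct tails and distinct heads. Put
$$L=\lceil\log N\rceil,\qquad s=\lceil N/L^2\rceil,\qquad D=4sL,$$
so that $DL=O(N)$.

**Phase 1: merging.** Alice orders her edges uniformly at random and cuts the sequence into at most $L^2$ batches of size at most $s$. Bob maintains a graph $H$, initially his own. For each batch in turn:

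1. Alice sends the set of endpoints of its edges, without their pairing.
2. Bob gives every component of $H$ a fresh, independent, uniform color from $[L^2]$. He sends the colors of those endpoints.
3. Alice sends the edges of the batch whose endpoints have different colors, and Bob adds them to $H$.

Steps 1 and 2 cost $O(s\log L)$ bits. In step 3, Alice marks the tails among the endpoints with $2s$ bits and spends $L$ bits on each head. If $S$ edges are sent in all, the phase costs $S\log N+O(N\log\log N)$ bits. Alice aborts if $S$ would exceed $c_{\mathsf B}+D$.

For the analysis, run the phase without this cutoff. A sent edge is *wasted* if its endpoints are already connected by Bob's edges and the sent edges that precede it in the order. An unsent edge is *missed* if its endpoints lie in different components of the final $H$.

**Claim 5.3.** *With probability at least $1-1/(2L)$, at most $D$ edges are wasted or missed.*

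*Proof.* When its batch was processed, a missed edge joined two different components that received the same color. So the expected number of missed edges is at most $N/L^2\le s$.

Let $H_t$ consist of Bob's edges and the sent edges among the first $t$. Let $\kappa_t$ be the probability that edge $t+1$ joins two components of $H_t$. Conditioned on the first $t_0$ edges and on $H_{t_0}$, the remaining edges are in uniformly random order. Hence, for $t\ge t_0$, edge $t+1$ joins two components of $H_{t_0}$ with probability exactly $\kappa_{t_0}$. In particular, $\kappa_t$ is nonincreasing.

Suppose the batch containing edge $t+1$ starts with edge $t_0+1$. Edge $t+1$ is wasted only if it joins two components of $H_{t_0}$ but not of $H_t$, which has probability $\kappa_{t_0}-\kappa_t$. The sum over a batch is at most $s$ times the decrease of $\kappa$ within that batch. So the expected number of wasted edges is at most $s$. Markov's inequality finishes the proof. ∎

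Every sent edge that is not wasted reduces the number of components. Thus $S\le c_{\mathsf B}+D$ in the event of Claim 5.3, and Alice does not abort.

**Phase 2: the unsent edges.** Call a component of $H$ *large* if it has more than $\sqrt N$ vertices, and *small* otherwise. Bob numbers the large components, of which there are at most $\sqrt N$.

Alice sends the set of tails of the unsent edges, using $N$ bits. For each tail, Bob says whether its component is large, and if so he sends its number. Let $m_1$ tails lie in large components and $m_2$ in small ones, so $m_1+m_2=m-S$. Bob's reply costs $\frac12m_1\log N+O(N)$ bits.

Alice forms a word $X$ indexed by the heads of the unsent edges. For an unsent edge $u\to y$, the entry $X_y$ is the number of the component of $u$ if that component is large. Otherwise $X_y$ is the vertex $u$. She sends the set of heads and the type of each entry, using $O(N)$ bits.

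Call an entry $X_y$ *internal* if it is the number of a large component containing $y$, or a vertex of a small component containing $y$. Only missed edges give non-internal entries. Bob lists all words of the announced types with at most $D$ non-internal entries. There are at most
$$2^N\cdot N^D\cdot N^{m_2/2}$$
such words.

Alice sends the value at $X$ of a public random hash function with $\lceil\frac12m_2\log N\rceil+DL+2N$ output bits. Bob aborts unless exactly one listed word has this hash value. In the event of Claim 5.3, $X$ is on the list, and he recovers it except with probability $2^{-N}$. The word $X$ and the graph $H$ determine the components of the whole graph, because each entry names the component of $H$ to which $y$ is joined.

**Phase 3: verification.** If the decoded word gives a disconnected graph, Bob sends one of its components as an $N$-bit vector. None of his edges leaves this set, and Alice checks that none of hers does.

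If the decoded word gives a connected graph, Bob names the at most $D$ heads with non-internal entries. Alice sends her edges with these heads, and Bob checks that they make $H$ connected.

The parties abort if the check fails, so any output is correct. This phase costs $O(N)$ bits and succeeds whenever $X$ was recovered. The total abort probability is at most $1/(2L)+2^{-N}\le1/\log N$.

**Total cost.** Up to an additive $O(N\log\log N)$, the communication is
$$\Bigl(S+\frac{m-S}2\Bigr)\log N=\frac{m+S}2\log N\le\frac{N-c_{\mathsf A}+c_{\mathsf B}+D}2\log N\le\frac12N\log N+O(N).$$
This proves Lemma 5.2. ∎
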